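\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\bif}{\mathrm{bif}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\title[Dynatomic Galois groups in families]{An asymptotic open image theorem for dynatomic polynomials and their specializations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any one-parameter family of rational maps of degree $d\ge2$ over a number field, neither isotrivial nor flexible Latt\`es. We prove that almost all roots of its $n$th dynatomic polynomial have degree $d^{(1-o(1))n}$, and that the Galois group has large alternating composition factors and order at least $\exp(cd^n)$. If the bifurcation locus is compact, a bounded number of irreducible factors contain all but $o(d^n)$ of the roots. For each large $n$, these statements remain true for all but finitely many specializations of bounded degree. For the family $P(z)+t$, where $P$ is an arbitrary polynomial, a single factor contains almost all the roots.
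\end{abstract}

\maketitle

\section{Introduction}

Let $k\subset\C$ be a number field, let $\Lambda$ be a smooth, geometrically irreducible affine curve over $k$, and let $f=(f_t)_{t\in\Lambda}$ be an algebraic family of rational maps of degree $d\ge2$ defined over $k$. The familiar example is $f_t(z)=z^2+t$. We write $k_t$ for the field of definition of $t\in\Lambda(\bar k)$ and call $[k_t:k]$ the degree of $t$.

For large $n$, the points of exact period $n$ of $f$ are the roots of the dynatomic polynomial $\Phi_n$, so that irreducible factors of $\Phi_n$ correspond to Galois orbits of these points. Let $G_n$ be their Galois group over $\bar k(\Lambda)$, and let $G_{n,t}$ be the corresponding group for $f_t$ over $k_t$. Galois automorphisms commute with the dynamics. Both groups therefore embed in $W_n=(\Z/n\Z)\wr S_r$, where $r\sim d^n/n$ is the number of cycles. Note that $\log|W_n|\sim d^n\log d$.

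\begin{prob}\label{problem}
For an arbitrary family $f$, determine how large the groups $G_n$ and $G_{n,t}$ are, and how $\Phi_n$ and its specializations factor.
\end{prob}

For $z^d+t$ one has $G_n=W_n$, by work of Bousch \cite{Bousch}, Lau and Schleicher \cite{LS}, and Morton \cite{Morton96,Morton98}. For $z^2+t$ and $n\in\{5,6,7,9\}$, Krumm \cite{Krumm} proved that $G_{n,t}=W_n$ for all but finitely many rational $t$. These results depend on an exact description of the ramification, which is not available for a general family. In that generality the closest earlier result is due to Ji and Xie \cite{JX}, who extended work of Doyle and Poonen \cite{DP} by showing that the gonality of dynatomic curves tends to infinity. Outside the flexible Latt\`es case they also show that the ratio of genus to degree tends to infinity.

We give an asymptotic answer to Problem \ref{problem}. Call $f$ \emph{admissible} if it is not isotrivial and is not a flexible Latt\`es family. In the excluded cases $\log|G_n|=O(n)$.

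\begin{thm}\label{general}
Let $f$ be admissible, and fix $D\ge1$ and $0<\epsilon<1$. If $n$ is large enough, the following hold for $G=G_n$, and for $G=G_{n,t}$ with all but finitely many $t$ of degree at most $D$.
\begin{enumerate}
\item[(a)] All but $\epsilon d^n$ of the points of exact period $n$ lie in $G$-orbits of size at least $d^{(1-\epsilon)n}$.
\item[(b)] Among the composition factors of $G$, counted with multiplicity, there are alternating groups $A_{m_1},\dots,A_{m_s}$ with
\[m_i\ge d^{(1-\epsilon)n}\quad\text{and}\quad \sum_i m_i\ge\frac{1-\epsilon}{2d-2}\cdot\frac{d^n}{n}.\]
\item[(c)] We have $\log|G|\ge\frac{1-\epsilon}{2d-2}\log|W_n|$.
\end{enumerate}
\end{thm}

Part (a) can be sharpened to a bound on the number of factors when the bifurcation locus is a compact subset of $\Lambda(\C)$. This holds, for instance, for every polynomial family in which each critical point is either persistently preperiodic or escapes for all $t$ near the punctures of $\Lambda$.

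\begin{thm}\label{compact}
Let $f$ be admissible with compact bifurcation locus. There is a constant $C$, depending only on $f$, such that for $D$, $\epsilon$, $n$ and $G$ as in Theorem \ref{general}, at most $CD$ orbits of $G$ contain all but $\epsilon d^n$ of the points of exact period $n$.
\end{thm}

\begin{thm}\label{giant}
Let $P\in k[z]$ be any polynomial of degree $d\ge2$, let $f_t(z)=P(z)+t$, and fix $\epsilon>0$. If $n$ is large enough, then $\Phi_n$ has an absolutely irreducible factor of degree at least $(1-\epsilon)d^n$ in $z$. For all but finitely many $t\in k$, the polynomial $\Phi_n(t,z)$ has a $k$-irreducible factor of degree at least $(1-\epsilon)d^n$.
\end{thm}

Examples in \S\ref{examples} show that in Theorem \ref{compact} one can neither reduce the number of orbits to one nor dispense with a remainder, and that the constant in Theorem \ref{general}(c) cannot be replaced by $1-\epsilon$. Our results do fall short of a full solution of Problem \ref{problem}. They do not identify $G_n$ exactly, and they say nothing about the small factors. The finite exceptional sets depend on $n$ and are not effectively determined, so nothing follows about uniform boundedness of rational periodic points.

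The proof compares two counts. Let $h$ be the mass of the bifurcation measure. Using the places of bad reduction, we show that Galois orbits of size at most $d^\ell$ carry at most $h\ell+O(1)$ ramification points per periodic point, on average. By complex analysis, we show that the curve $f_t^n(z)=z$ has about $hnd^n$ simple ramification points. Together these force $\ell$ to be close to $n$. For Theorems \ref{compact} and \ref{giant} the second count is needed with error $o(d^n)$, that is, with relative error $o(1/n)$.

Several ideas are borrowed. The first count refines Baker's lower bound for Green's functions \cite{Baker}, and uses the regularized energy of Favre and Rivera-Letelier \cite{FRL}. The use of area to bound parameter derivatives from below comes from De Th\'elin, Gauthier and Vigny \cite{DGV}, and our cutoffs are d.s.h.\ functions in the sense of Dinh and Sibony. Inverse branches are counted as in \cite{BD}. The ramification points we construct are the cusps of small Mandelbrot sets, as in \cite{McM00}.

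In \S\ref{prelim} we reduce the study of specializations to that of certain subgroups of $G_n$. The two counts are made in \S\ref{valuation} and \S\ref{ramification} and compared in \S\ref{orbits}. Theorems \ref{general} and \ref{compact} are proved in \S\ref{groups}, and Theorem \ref{giant} in \S\ref{translates}. Examples and a density statement are given in \S\ref{examples}.

\section{Preliminaries}\label{prelim}

Throughout, $f$ is admissible, $n$ is large, $N=d^n$, and $K=\bar k(\Lambda)$. Let $\Omega\subset\PP^1(\bar K)$ be the set of points of exact period $n$, and let $\LL=K(\Omega)$. Thus $N-O(\sqrt N)\le|\Omega|\le N+1$. The multiplier of $x\in\Omega$ is denoted $\lambda(x)$; it is not $1$, because $f$ has only finitely many parabolic cycles. For any absolute value, $[x,y]$ is the chordal distance and $\|f'\|$ the spherical derivative. The letter $C$ denotes positive constants independent of $n$.

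We use the following remark repeatedly. If $H_1\le H$ has index at most $e$ and $m!/2>e!$, with $m\ge5$, then $A_m$ has the same multiplicity as a composition factor of $H_1$ and of $H$. Indeed, the core of $H_1$ is normal of index at most $e!$ in both groups.

Passing to a finite cover of $\Lambda$ preserves the hypotheses of Theorems \ref{general} and \ref{compact}, multiplies $D$ by a constant, and replaces our Galois groups by subgroups of bounded index. We may therefore assume that any given finite set of points of $\PP^1(\bar K)$ consists of \emph{marked points}, meaning morphisms $\Lambda\to\PP^1$ over $\bar k$. In particular the critical points $c$ are marked. Let $e_c$ be the generic local degree at $c$.

A marked point $b$ has a bifurcation measure $\mu_b$ on $\Lambda(\C)$, with $\mu_{f(b)}=d\mu_b$. Its mass is the canonical height $\hat h(b)$ over $K$ \cite{GV}. We call $b$ \emph{active} if $\hat h(b)>0$. Put
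\[\mu_\bif=\sum_c(e_c-1)\mu_c,\qquad h=\sum_c(e_c-1)\hat h(c).\]
The support of $\mu_\bif$ is the bifurcation locus \cite{DeM}. This is nonempty by McMullen's theorem \cite{McM87}, so $h>0$.

The next lemma disposes of persistent relations between critical orbits.

\begin{lem}\label{entry}
After passing to a finite cover, there are an integer $q\ge1$ and finitely many active marked points $a$, called \emph{entry points}, with the following properties.
\begin{enumerate}
\item[(a)] The point $f^{q-1}(a)$ is critical, and $f^j(a)$ is not critical for $j\ge q$.
\item[(b)] We have $f^m(c)\ne a$ for every critical point $c$ and every $m\ge1$.
\item[(c)] If $M_a$ is the local degree of $f^q$ at $a$, then $\sum_a(M_a-1)\mu_a=\mu_\bif$.
\end{enumerate}
\end{lem}
\begin{proof}
An active critical point $c$ is not preperiodic, so its orbit contains a last critical point $f^{m(c)}(c)$. Let $q-1=\max m(c)$, and take as entry points the preimages under $f^{q-1}$ of these last critical points. Then (a) is clear and (b) follows from the choice of $q$. Fix a last critical point $c_0$. By the chain rule,
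\[\sum_{a\in f^{-(q-1)}(c_0)}(M_a-1)=\sum_{c}(e_c-1)d^{q-1-m(c)},\]
where $c$ runs over the critical points with $f^{m(c)}(c)=c_0$. Since $\mu_a=d^{1-q}\mu_{c_0}$ and $\mu_c=d^{-m(c)}\mu_{c_0}$, this gives (c).
\end{proof}

For $H\le G_n$, we call $\gen(\LL^H)/[G_n:H]$ the \emph{relative genus} of $H$.

\begin{lem}\label{special}
Fix $n$ and $D$. For all but finitely many $t$ of degree at most $D$, there are subgroups $H_1\le H\le G_n$ such that $[H:H_1]\le2D$, the relative genus of $H$ is at most $\gen(K)+2D$, and $H_1$ is isomorphic as a permutation group to a normal subgroup of $G_{n,t}$. If $D=1$ we may take $H=H_1$.
\end{lem}
\begin{proof}
Let $\LL_k=k(\Lambda)(\Omega)$. Outside a finite set of $t$, the group $G_{n,t}$ is a decomposition group $H_t\le\Gal(\LL_k/k(\Lambda))$, and the fixed field of $H_t$ has a place with residue field $k_t$. After discarding finitely many more $t$, we may assume that this fixed field has infinitely many places of degree at most $D$. Put $H_1=H_t\cap G_n$. If $D=1$, then $\gen(\LL^{H_1})\le1$ by Faltings's theorem.

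In general, Frey's theorem \cite{Frey} gives a nonconstant $\varphi\in\LL^{H_1}$ of degree at most $2D$. Define $H$ by $\LL^H=K(\varphi)$. Then $[H:H_1]\le2D$, and the Castelnuovo--Severi inequality gives $\gen(\LL^H)\le(\gen(K)+2D)[G_n:H]$.
\end{proof}

\section{An estimate in valuation theory}\label{valuation}

The places of $K$ are the points of $\Lambda(\bar k)$ together with a finite set $\Sigma$ of punctures. For each place $v$ put $|\cdot|_v=e^{-\ord_v}$, and fix an extension to $\bar K$. Let $\E$ denote the average over $\sigma\in\Gal(\bar K/K)$. The product formula reads $\sum_v\E\log|\sigma y|_v=0$.

\begin{prop}\label{upper}
There is a constant $C_0=C_0(f)$ such that the following hold for every $T\subseteq\Omega$ with $f(T)=T$.
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{v\in\Lambda}\E\sum_{x\in\sigma T}\ord_v(\lambda(x)-1)\le hn|T|+O(n^2\sqrt N)$.
\item[(b)] If $1\le\ell\le n$ and $T$ is partitioned into sets $T_i$ of size at most $d^\ell$, then
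\[\sum_{v\in\Lambda}\E\sum_i\sum_{\substack{x,y\in\sigma T_i\\x\ne y}}-\log[x,y]_v\le(h\ell+C_0)|T|+O(n^2\sqrt N).\]
\end{enumerate}
\end{prop}

We use the standard theory of the canonical measure $\mu_v$ and the normalized Green's function on the Berkovich line \cite[Chaps.~8, 10]{BR}. The latter has the form
\[g_v(x,y)=-\log[x,y]_v+u_v(x)+u_v(y),\qquad\int g_v(x,y)\,d\mu_v(y)=0,\]
where $u_v$ is bounded, and $u_v=0$ for $v\in\Lambda$. It does not depend on the coordinate, and it is a positive semidefinite kernel on the nonclassical points. For distinct periodic points $x,y$,
\begin{equation}\label{green}
\sum_v\E\, g_v(\sigma x,\sigma y)=0.
\end{equation}
Factoring the Jacobian of a homogeneous lift of $f$ into linear forms gives
\begin{equation}\label{jacobian}
\log\|f'(x)\|_v=L_v-\sum_c(e_c-1)g_v(x,c)+2u_v(f(x))-2u_v(x),
\end{equation}
where the constants $L_v$ vanish for $v\in\Lambda$ and satisfy $\sum_{v\in\Sigma}L_v=h$.

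Now fix $v\in\Sigma$, and drop it from the notation. Choose the coordinate so that $0$ and $\infty$ are critical points. Let $D(x,r)$, for $r\le1$, be the open chordal disc, and $\zeta(x,r)$ its boundary point. The residue characteristic is zero, so a component of the preimage of such a disc that contains no critical point is mapped isomorphically onto it \cite[Thm.~6.3.2]{Berk}. This component omits $0$ and $\infty$. It is therefore again a chordal disc, and $f$ multiplies distances on it by the constant $\|f'\|$.

Let $L\ge2$ be a Lipschitz constant for $f$. Up to a constant, $u=\sum_{j\ge0}d^{-j-1}\beta\circ f^j$, where $\beta$ is bounded and is constant on all discs of some radius $r_0<1/L$. Consequently:
\begin{equation}\label{osc}
\parbox{0.85\textwidth}{if the first $\ell$ iterates of a disc, starting with the disc itself, have radius at most $r_0$, then $u$ varies by $O(d^{-\ell})$ on it.}
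\end{equation}

There are at most $2d-2$ attracting cycles at $v$ \cite{BIJL}, so $|\lambda(x)|\ge1$ for all $x\in\Omega$. It follows that $\|(f^j)'(x)\|\ge L^{-n}$ for $0\le j\le n$, and hence that $[x,c]\ge C^{-1}L^{-n}$ for all critical $c$.

For $y\in\Omega$, let $y_{-m}$ be its $m$th predecessor in the cycle. Let $\rho(y)$ be the largest $\varrho\le1$ such that, for $1\le m\le n$, the component of $f^{-m}D(y,\varrho)$ containing $y_{-m}$ has no critical point. The bounds just given show that $\rho(y)\ge e^{-An}$ for some constant $A$. Put $r=r_0e^{-An}L^{-2n}$, and for $T\subseteq\Omega$ define
\[\epsilon_v(T)=\sup_{z,\ s\ge r}\Big|\sum_{x\in T}g_v(x,\zeta(z,s))\Big|.\]

\begin{lem}\label{equi}
We have $\E\,\epsilon_v(\sigma T)=O(n\sqrt N)$, uniformly in $T$.
\end{lem}
\begin{proof}
Let $\zeta_x=\zeta(x,r)$ and $Q_v(T)=\sum_{x,y\in T}g_v(\zeta_x,\zeta_y)\ge0$. By \eqref{osc}, $u$ varies by $O(N^{-2})$ on discs of radius $r$. Hence $Q_v(T)\le\sum_{x\ne y}g_v(x,y)+CnN$. Since $g_v\ge0$ for $v\in\Lambda$, equation \eqref{green} gives $\sum_{v\in\Sigma}\E\,Q_v(\sigma T)\le CnN$.

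If $\zeta=\zeta(z,s)$ with $s\ge r$, then $g(x,\zeta)=g(\zeta_x,\zeta)+O(N^{-2})$ and $g(\zeta,\zeta)\le Cn$. The Cauchy--Schwarz inequality now gives $\epsilon_v(T)\le C(nQ_v(T))^{1/2}+1$.
\end{proof}

\begin{lem}\label{radius}
If $f(T)=T$, then $\sum_{y\in T}\log(1/\rho(y))\le C|T|+Cn\,\epsilon_v(T)$.
\end{lem}
\begin{proof}
For a critical point $c$ and $1\le m\le n$, let $W$ be the largest disc about $f(c)$ which $f^{m-1}$ maps isomorphically onto a disc $D(f^m(c),\varrho_0)$ with $\varrho_0\le1$. Define
\[\phi_{m,c}(z)=\log\frac{\varrho_0}{\max([f^{m-1}(z),f^m(c)],\,e^{-An})}\quad(z\in W),\]
and $\phi_{m,c}=0$ outside $W$. If $W$ does not exist or $\varrho_0\le e^{-An}$, put $\phi_{m,c}=0$.

Suppose that $\rho(y)<\varrho\le1$, and let $m$ be the first index for which the pullback of $D(y,\varrho)$ contains a critical point $c$. Then $\varrho\le\varrho_0$, $y_{1-m}\in W$, and $[y,f^m(c)]<\varrho$. Integrating $d\varrho/\varrho$ over $(\rho(y),1)$, we get
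\[\log(1/\rho(y))\le\sum_{m,c}\phi_{m,c}(y_{1-m}).\]
Each nonzero $\phi_{m,c}$ has the form $g(\cdot,\zeta')-g(\cdot,\zeta)+\int\phi_{m,c}\,d\mu$, where $\zeta$ and $\zeta'$ bound discs of radius at least $r$. Because $f^{m-1}$ is injective on $W$,
\[\int\phi_{m,c}\,d\mu\le d^{1-m}\int-\log[z,f^m(c)]\,d\mu(z)\le Cd^{-m}.\]
Thus $\sum_{z\in T}\phi_{m,c}(z)\le Cd^{-m}|T|+2\epsilon_v(T)$. Summing over $m$ and $c$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
We have $g(x,c)\ge g(x,\zeta(c,r))-O(N^{-2})$. Summing \eqref{jacobian} over the invariant set $T$ therefore gives
\begin{equation}\label{lyap}
\sum_{x\in T}\log\|f'(x)\|_v\le L_v|T|+C(\epsilon_v(T)+1).
\end{equation}
Since $|\lambda(x)-1|_v\le|\lambda(x)|_v$ for $v\in\Sigma$, part (a) follows from the product formula, \eqref{lyap} and Lemma \ref{equi}.

For (b), put $r_x=r_0\,\rho(f^\ell(x))/\|(f^\ell)'(x)\|$. The discs $f^jD(x,r_x)$, for $0\le j\le\ell$, have radius at most $r_0$. Apply positivity of $g$ to the points $\zeta(x,r_x)$ with $x\in T_i$. By \eqref{osc},
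\[0\le\sum_{x\ne y\in T_i}g(x,y)+\sum_{x\in T_i}\big(\log(1/r_x)+C\big)+C|T_i|^2d^{-\ell}.\]
The last term is at most $C|T_i|$. Summing over $i$ and using \eqref{lyap} and Lemma \ref{radius}, we obtain
\[-\sum_i\sum_{x\ne y\in T_i}g_v(x,y)\le(\ell L_v+C)|T|+Cn(\epsilon_v(T)+1).\]
Apply this to each $\sigma T$, average, and sum over $v\in\Sigma$. Part (b) follows from \eqref{green} and Lemma \ref{equi}.
\end{proof}

\section{Ramification of dynatomic curves}\label{ramification}

A \emph{fold} is a point $(t,z)\in\Lambda\times\PP^1$ such that $z$ has exact period $n$ under $f_t$, the curve $f_t^n(z)=z$ is smooth at $(t,z)$, and its projection to $\Lambda$ has ramification index $2$ there. Since $f$ is an automorphism of this curve over $\Lambda$, folds come in cycles of length $n$.

\begin{prop}\label{folds}
If $\theta\ge0$ is smooth and has compact support in $\Lambda(\C)$, then
\[\sum_{\text{folds }(t,z)}\theta(t)\ge nN\int\theta\,d\mu_\bif-o(N).\]
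\end{prop}

The proof occupies this section. By a partition of unity we may assume that $\theta$ is supported in a coordinate disc $U$, with $U\Subset U'\Subset\Lambda(\C)$ for a larger disc $U'$. Let $\omega$ be the Fubini--Study form of mass $1$. The Green function of the family provides a function $u(t,z)$ on $U'\times\PP^1$, H\"older of some exponent $\alpha>0$, such that $\omega+dd^cu(t,\cdot)$ is the equilibrium measure of $f_t$ and
\[\mu_b=b^*\omega+dd^c[u(t,b(t))]\]
for every marked point $b$. In particular $\mu_b$ gives mass $O(s^\alpha)$ to discs of radius $s$ in $U$.

\subsection{An approximation lemma}
This is the only step of the proof of Proposition \ref{folds} that uses the arithmetic nature of the family.

\begin{lem}\label{approx}
Let $b,b',b''$ be marked points, with $b'$ active and $f^m(b)\ne b'$ for all $m\ge m_0$. Fix $\kappa>0$ and put $\vartheta_m=\kappa n/(1+(m-\log_dn)^2)$. Then
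\[\sum_{m\ge m_0}d^{-m}\mu_{b''}\big\{t\in U:[f_t^m(b(t)),b'(t)]\le e^{-\vartheta_m}\big\}=o(1/n).\]
\end{lem}
\begin{proof}
Let $w_m(t)=-d^{-m}\log[f_t^m(b(t)),b'(t)]\ge0$. By \cite{CS}, the point $b'(t)$ is not preperiodic when $t$ is algebraic of large height, and such $t$ are dense in $U'$. For these $t$ we have $w_m(t)\to0$. This is clear if $b(t)$ is preperiodic. Otherwise it is Silverman's theorem \cite[Thm.~E]{Sil} that, for a map over a number field, the distance from the $m$th point of an infinite orbit to a non-exceptional point is $\exp(-o(d^m))$.

Using holomorphic lifts, write $w_m=\Gamma_m-v_m$, where $v_m$ is subharmonic and $\Gamma_m$ converges uniformly on $U'$ to a continuous function $\Gamma$. No subsequence of $v_m$ tends to $-\infty$. Any $L^1_{\rm loc}$ limit $v$ satisfies $v\le\Gamma$ everywhere and $v\ge\Gamma$ on a dense set, so $v=\Gamma$ by upper semicontinuity. The measure $\nu=\mu_{b''}|_U$ has H\"older potentials. Hence $\int w_m\,d\nu\to0$, and $\nu\{w_m\ge x\}\le Ce^{-x/C}$ uniformly in $m$ \cite{DNS}.

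Put $x_m=nd^{-m}$. The $m$th term of the sum, multiplied by $n$, equals
\[x_m\,\nu\{w_m\ge\kappa x_m/(1+\log_d^2x_m)\}.\]
The total of the terms with $x_m\notin[1/R,R]$ tends to $0$ as $R\to\infty$, uniformly in $n$. For fixed $R$ there are boundedly many other terms, and each tends to $0$ as $n\to\infty$.
\end{proof}

\subsection{Expansion along the orbit of an entry point}
Fix an entry point $a$, and write $\mu=\mu_a$ and $M=M_a$. Conjugating by a holomorphic family of M\"obius maps over $U'$, we assume that $a=0$. Put
\[\xi_j(t)=f_t^j(0),\qquad p_j=1+\|\xi_j'\|^2,\qquad\ell=\lceil5\log_dn\rceil,\qquad n'=n-\ell.\]
Let $\epsilon_0=d^{-q}/200$ and $\eta=N^{-\epsilon_0}$, and define $\vartheta_m$ with $\kappa=\epsilon_0(\log d)/(10d)$. Note that every fixed power of $n$ is eventually smaller than every fixed positive power of $1/\eta$.

Say that a function has \emph{size} $S\ge1$ if it is a difference of two locally Lipschitz subharmonic functions on $U'$, each bounded by $S$ in absolute value. Under sums, maxima and minima, sizes at most add, up to a constant factor. Homogeneous coordinates of $\xi_j$ can be chosen with logarithmic norm $O(d^j)$. It follows that $\log p_j$ has size $O(d^j)$ and that $\int_Up_j=O(d^j)$.

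If $0\le\chi\le1$ has size $S$, then $\int_U|dd^c\chi|$ and $\int_U|\nabla\chi|^2$ are $O(S)$. Therefore, if $\theta=\sum\theta_i$ is a standard smooth partition of mesh $s$, we have
\begin{equation}\label{mesh}
\sum_i\int|dd^c(\theta_i\chi)|\le C(S+s^{-2}).
\end{equation}
By the \emph{cutoff} for a condition $w\ge\vartheta$ we mean the function $\min(w,\vartheta)-\min(w,\vartheta-1)$. It equals $1$ where $w\ge\vartheta$ and vanishes where $w\le\vartheta-1$.

\begin{lem}\label{cutoff}
Put $A=10/\alpha+4$ and $J=\lceil(A+2)\log_dn\rceil$. There is a function $0\le\chi\le1$ of size $O(n^2d^{n'})$, with $\int\theta\chi\,d\mu=o(1/n)$, such that wherever $\chi<1$ we have
\begin{align}
p_j&\ge n^{-A}d^{j-i}p_i&&(0\le i<j\le n'),\label{expand}\\
[\xi_j,c]&\ge e^{-\vartheta_j}&&(q\le j<J,\ c\text{ critical}).\label{early}
\end{align}
\end{lem}
\begin{proof}
Let $\chi_1$ be the cutoff for $\log(p_i/p_j)\ge A\log n-(j-i)\log d$. It has size $O(d^j+n)$. Choose a smoothing $u_s$ of $u$ with $|u-u_s|\le Cs^\alpha$ and second derivatives $O(s^{-2})$. In the identity $d^j\mu=\xi_j^*\omega+dd^c[u(t,\xi_j)]$, write $u=u_s+(u-u_s)$ and integrate the last term by parts. This gives
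\[d^j\int\theta\chi_1\,d\mu\le Cs^{-2}\int_U\chi_1p_j+Cs^\alpha(d^j+n).\]
On the support of $\chi_1$ we have $p_j\le e\,n^{-A}d^{j-i}p_i$, so $\int_U\chi_1p_j\le Cn^{-A}d^j$. Taking $s=n^{-5/\alpha}$ yields $\int\theta\chi_1\,d\mu=O(n^{-4})$. The sum over all $i<j$ is $O(n^{-2})$.

Next let $\chi_2$ be the cutoff for $-\log[\xi_j,c]\ge\vartheta_j$. It also has size $O(d^j+n)$. Where $\xi_j$ is close to $c$ we have $d^j\mu=\mu_c+dd^c\psi$ with $|\psi|\le C[\xi_j,c]^\alpha$. Hence
\[\int\theta\chi_2\,d\mu\le Cd^{-j}\mu_c\{t\in U:[\xi_j,c]\le e^{1-\vartheta_j}\}+Cn\,e^{-\alpha\vartheta_j}.\]
For $j<J$ we have $\vartheta_j\ge n/(C\log^2n)$, so the last term is negligible. The first term vanishes unless $c$ is active. In that case its sum over $j$ is $o(1/n)$, by Lemmas \ref{entry}(a) and \ref{approx}.

Let $\chi$ be the minimum of $1$ and the sum of all these cutoffs.
\end{proof}

\subsection{Counting approximate returns}
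Take a partition $\theta=\sum\theta_i$ of mesh $\eta^{32}$, and choose $t_i\in\supp\theta_i$. Let $\omega_0$ be normalized area measure on $|z|<\eta^{31}$. We freeze the parameter during the last $\ell$ steps, putting
\[\tilde\xi_i=f_{t_i}^\ell\circ\xi_{n'},\qquad\pi_i=(f_{t_i}^\ell)^*\omega_0,\qquad\nu_i=\xi_{n'}^*\pi_i=\tilde\xi_i^*\omega_0.\]
Let $\gamma(t)$ be the coefficient of $z^M$ in $f_t^q(z)-\xi_q(t)$, in a local coordinate at $\xi_q(t)$. Discard the index $i$ if $|\gamma(t_i)|<2\eta$, or if at $t_i$ another entry point lies within $2\eta$ of $0$.

Call $t\in\supp\theta_i$ \emph{good for $i$} if the following hold: $i$ is not discarded; $\chi(t)<1$; and $\xi_{n'}(t)$ is the image of a point of $|z|<\eta^{31}$ under an inverse branch of $f_{t_i}^\ell$ defined on $|z|<\eta$.

\begin{lem}\label{count}
We have $\displaystyle\sum_i\int_{\text{good for }i}\theta_i\,d\nu_i\ge N\int\theta\,d\mu-o(N/n)$.
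\end{lem}
\begin{proof}
The difference $\omega_0-\omega$ has a potential that is $O(n)$. Thus
\[\pi_i=d^\ell\big(\omega+dd^cu(t_i,\cdot)\big)+dd^cO(n).\]
Since $d^\ell|u(t,\cdot)-u(t_i,\cdot)|\le1$ near $\supp\theta_i$, we get $\nu_i=N\mu+dd^cO(n)$ there. It follows that $\int\theta_i\,d\nu_i=N\int\theta_i\,d\mu+O(n)$. There are $O(\eta^{-64})$ indices, so these errors are negligible.

The discarded $t_i$ lie within $\eta^{1/C}$ of a fixed finite set, and so account for mass $o(N/n)$. By \eqref{mesh} and Lemma \ref{cutoff},
\[\sum_i\int\theta_i\chi\,d\nu_i\le N\int\theta\chi\,d\mu+Cn(n^2d^{n'}+\eta^{-64})=o(N/n).\]

It remains to consider the part $\pi_i'$ of $\pi_i$ that is not carried by inverse branches defined on $|z|<\eta$. Let $b_i$ be its mass. Classifying the pullbacks of this disc according to the first critical point they meet, we find
\[b_i\le\sum_{m=1}^\ell\sum_cd^{\ell-m+1}\,\mathbf 1\{|f_{t_i}^m(c(t_i))|<\eta\}.\]
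As $0\le\pi_i'\le\pi_i$, the chordal logarithmic potential of $\pi_i'$ is $O(d^\ell)$. Hence $\xi_{n'}^*\pi_i'=b_id^{n'}\mu+dd^cO(d^\ell)$, and
\[\sum_i\int\theta_i\,\xi_{n'}^*\pi_i'\le CN\sum_{m,c}d^{-m}\mu\{t\in U:|f_t^m(c(t))|<2\eta\}+Cd^\ell\eta^{-64}.\]
This is $o(N/n)$ by Lemmas \ref{entry}(b) and \ref{approx}.
\end{proof}

\subsection{The return map near a good parameter}

\begin{lem}\label{local}
Let $t_1$ be good for $i$. Put $\lambda=\|(f_{t_1}^{n-q})'(\xi_q(t_1))\|$, and let $\Delta$ be the disc $|t-t_1|<\eta^{28}/\lambda$. Then $\lambda\ge N^{1/3}$, and the following hold.
\begin{enumerate}
\item[(a)] The functions $\xi_n$ and $\tilde\xi_i$ are injective on $\Delta$, and $\xi_n$ has a zero $t_0$ with $|t_0-t_1|\le C\eta^{30}/\lambda$.
\item[(b)] There are $M-1$ folds $(t,z)$ with $|t-t_1|\le C\eta^{30}/\lambda$ and $|z|\le2\eta^{40}$.
\item[(c)] At these folds, and at $(t_0,0)$, we have $\|(f_t^{n-q})'(f_t^q(z))\|=(1+o(1))\lambda$. Moreover $\|f_t'(f_t^j(z))\|$ is $O(\eta^{40})$ for $j=q-1$ and is at least $\eta^3/2$ for $q\le j<n$.
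\end{enumerate}
\end{lem}
\begin{proof}
Put $\lambda_{j,m}=\|(f_{t_1}^{m-j})'(\xi_j(t_1))\|$. We first show that
\begin{equation}\label{hyp}
\lambda_{j,m}\ge\eta^3d^{(m-j)/2}\quad(q\le j<m\le n),\qquad|\xi_n'(t_1)|\ge\eta\lambda.
\end{equation}
There are three ranges of times.

Before time $J$, use \eqref{early} and the bound $\|f_t'(z)\|\ge C^{-1}\prod_c[z,c]^{e_c-1}$. Since $\sum_j\vartheta_j\le4\kappa n$, we get $\lambda_{j,m}\ge n^{-C}\eta$ for $q\le j<m\le J$.

Between times $J$ and $n'$, use $\xi_{j+1}'=f'(\xi_j)\xi_j'+O(1)$. By \eqref{expand} we have $\sum_{J\le j\le n'}1/\|\xi_j'\|=O(1/n)$. Hence, in this range,
\[\lambda_{j,m}=(1+o(1))\frac{\|\xi_m'\|}{\|\xi_j'\|}\ge\tfrac12n^{-A/2}d^{(m-j)/2}.\]

After time $n'$, use the inverse branch of $f_{t_i}^\ell$. It is univalent on $|z|<\eta$ and omits the critical set of $f_{t_i}$, whose diameter is bounded below. Its spherical derivative on $|z|<\eta/2$ is therefore $O(1/\eta)$. Replacing $t_i$ by $t_1$ changes $f^\ell$ and its derivative by $O(n^C\eta^{32})$. Thus $|\xi_n(t_1)|\le2\eta^{31}$ and $\lambda_{n',n}\ge\eta/C$, and so $\lambda_{j,m}\ge n^{-C}\eta$ for $n'\le j<m\le n$.

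Together these give the first part of \eqref{hyp}, and $\lambda\ge N^{1/3}$. The second part follows from
\[|\xi_n'|\ge C^{-1}\lambda_{n',n}\|\xi_{n'}'\|-n^C,\qquad\|\xi_{n'}'\|\ge\lambda_{J,n'},\qquad\lambda_{q,J}\le n^C.\]

Next we bound the distortion, using affine coordinates centered at the points $\xi_j(t_1)$. Put $r=\eta^{20}/\lambda$. Perturb the parameter $t_1$ and the point $\xi_q(t_1)$ by $O(r)$, and let $\delta_j$ be the resulting displacement at time $j$. Then
\[\delta_{j+1}\le\lambda_{j,j+1}\delta_j(1+C\eta^{-3}\delta_j)+Cr.\]
Induction and \eqref{hyp} give $\delta_j\le C\eta^{-3}r\lambda_{q,j}\le C\eta^{14}d^{-(n-j)/2}$. Each of the derivatives $f'$ along the orbit, and also their product, therefore changes by a factor $1+O(\eta^{11})$.

In particular $|\xi_n|\le C\eta^{14}$ for $|t-t_1|\le r$. By Cauchy's estimate and \eqref{hyp}, $\xi_n'=(1+O(\eta))\xi_n'(t_1)$ on $\Delta$. So $\xi_n$ is injective on $\Delta$, its image contains the disc $|z|<\eta^{29}/4$, and it has a zero $t_0$ as in (a). The sequence of maps in which the last $\ell$ are frozen at $t_i$ satisfies the same estimates, with $\lambda$ changed by a factor $1+o(1)$. Hence $\tilde\xi_i$ is also injective on $\Delta$.

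Finally let $\beta=\gamma(t_1)\,(f_{t_1}^{n-q})'(\xi_q(t_1))$, so that $|\beta|\ge\eta\lambda/C$. Choose $\tau$ with $\beta\tau^{M-1}=1$. Since $M\le d^q$, the choice of $\epsilon_0$ gives $|\tau|\le\eta^{40}$, and $|\tau|^M=|\tau/\beta|\le r$. By the distortion bound,
\[f_t^n(z)=\xi_n(t)+\beta z^M(1+o(1))\qquad(t\in\Delta,\ |z|\le2|\tau|),\]
where the error is holomorphic and uniformly small. Use the coordinates $z=\tau\zeta$ and $\xi_n(t)=\tau s$. For $|\zeta|<3/2$ and $|s|<2^{M+1}$, the curve $f_t^n(z)=z$ is then a graph
\[s=\zeta-\zeta^M+o(1).\]
The derivative of this function has $M-1$ simple zeros near the roots of $M\zeta^{M-1}=1$. At these points the curve is smooth and simply ramified over $\Lambda$.

The estimates in (c) follow from the distortion bound and from the fact that $f^{q-1}(a)$ is critical. They show that, modulo $n$, the time $q-1$ is the only time at which the derivative is less than $\eta^{10}$ while the next $n-q$ derivatives exceed $\eta^{10}$. So the period is exactly $n$, and the $M-1$ points are folds.
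\end{proof}

\begin{proof}[Proof of Proposition \ref{folds}]
Let $Z_a$ be the set of zeros $t_0$ supplied by Lemma \ref{local}; it has $O(N)$ elements. By (c), $t_0$ determines $\lambda$ up to a factor $1+o(1)$. For fixed $i$, the good parameters leading to a given $t_0$ therefore lie in a single disc $\Delta$. Since $\tilde\xi_i$ is injective on $\Delta$, they have $\nu_i$-mass at most $1$. Boundedly many of the $\theta_i$ are nonzero on $\Delta$, and each varies there by $O(N^{-1/4})$. Lemma \ref{count} thus gives
\[\sum_{t_0\in Z_a}\theta(t_0)\ge N\int\theta\,d\mu_a-o(N/n).\]

Each $t_0\in Z_a$ yields $M_a-1$ cycles of folds. None of these is counted twice, even as $a$ varies. Indeed, the cycle determines the time $q-1$, as we just saw, and hence the point $z$. This point determines $a$, because the entry points are $\eta$-separated at the parameters in question. Then $(t,z)$ determines $\lambda$ up to a factor $1+o(1)$, and so determines $t_0$, by the injectivity of $\xi_n$ on $\Delta$. Summing over $a$ and applying Lemma \ref{entry}(c) completes the proof.
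\end{proof}

\section{The orbits of the Galois group}\label{orbits}

\begin{lem}\label{inertia}
Over each $v\in\Lambda$ there are at most $(2d-2)n$ folds. An inertia group of $G_n$ over $v$ moves at most $4d-4$ cycles of $\Omega$.
\end{lem}
\begin{proof}
Multiple roots of $f_v^n(z)=z$ lie on parabolic cycles. Suppose that such a cycle has period $p$, a multiplier of order $m$, and $\nu$ cycles of petals. Then $pm\mid n$, and the cycle accounts for $p(\nu m+1)\le2\nu n$ roots. Every cycle of petals attracts a critical point \cite[\S10]{Milnor}, so there are at most $(4d-4)n$ such roots in all. Each fold accounts for two of them, and inertia fixes all the other roots.
\end{proof}

For $H\le G_n$, let $H^0$ be the normal subgroup of $H$ generated by those inertia groups of $G_n$ over points of $\Lambda$ that are contained in $H$.

A fold $(v,z)$ is the reduction at $v$ of exactly two points $x,y\in\Omega$. They are interchanged by the inertia group $I_v$, and
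\begin{equation}\label{half}
-\log[x,y]_v=\ord_v(\lambda(x)-1)=\ord_v(\lambda(y)-1)=\tfrac12.
\end{equation}
Say that the fold is \emph{$\sigma$-internal} if $\{x,y\}\subseteq\sigma O$ for some $H^0$-orbit $O$.

\begin{lem}\label{internal}
Fix $B\ge0$ and a smooth function $0\le\theta\le1$ of compact support. Uniformly over all $H\le G_n$ of relative genus at most $B$, the average over $\sigma$ of the number of $\sigma$-internal folds is at least $nN\int\theta\,d\mu_\bif-o(N)$.
\end{lem}
\begin{proof}
If $I_v\le\sigma H\sigma^{-1}$, then every fold over $v$ is $\sigma$-internal. The probability that this inclusion fails is the proportion of points of $G_n/H$ moved by $I_v$. By the Riemann--Hurwitz formula, the sum of these proportions over all $v$ is at most $4B+4$. By Lemma \ref{inertia}, only $O(n)$ of the folds in Proposition \ref{folds} are lost on average.
\end{proof}

\begin{thm}\label{main}
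Fix $B\ge0$. The following hold uniformly over all $H\le G_n$ of relative genus at most $B$.
\begin{enumerate}
\item[(a)] For each $\epsilon>0$, the $H^0$-orbits of size at most $d^{(1-\epsilon)n}$ contain $o(N)$ points in total.
\item[(b)] If the bifurcation locus is compact, there is a constant $c_0=c_0(f)>0$ such that the $H^0$-orbits of size at most $c_0N$ contain $o(N)$ points in total.
\end{enumerate}
\end{thm}
\begin{proof}
Let $T$ be the union of the $H^0$-orbits of size at most $d^\ell$. Since $f$ commutes with $G_n$, we have $f(T)=T$. Apply Proposition \ref{upper}(b) to $T$, partitioned into orbits, and Proposition \ref{upper}(a) to $\Omega\setminus T$. All terms on the left sides are nonnegative. By \eqref{half}, each $\sigma$-internal fold contributes $1$ to one of the two sums for that $\sigma$. Lemma \ref{internal} now gives
\[nN\int\theta\,d\mu_\bif-o(N)\le(h\ell+C_0)|T|+hn(N-|T|).\]
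Equivalently,
\[\big(h(n-\ell)-C_0\big)|T|\le nN\Big(h-\int\theta\,d\mu_\bif\Big)+o(N).\]
For (a), take $\ell=\lceil(1-\epsilon)n\rceil$, let $n\to\infty$, and then let $\theta$ increase to $1$. For (b), take $\theta=1$ on the bifurcation locus and $\ell=n-\lceil(C_0+1)/h\rceil$.
\end{proof}

\section{Composition factors and specialization}\label{groups}

\begin{prop}\label{alternating}
Fix $B\ge0$ and $0<\epsilon<1$. For large $n$, every $H\le G_n$ of relative genus at most $B$ satisfies the conclusion of Theorem \ref{general}(b).
\end{prop}
\begin{proof}
Let $H^0$ act on the set of cycles, and let $O_1,O_2,\dots$ be its orbits of size at least $d^{(1-\epsilon/2)n}/n$. By Theorem \ref{main}(a), they contain $(1-o(1))N/n$ cycles. In each $O_i$ choose a maximal system of blocks, consisting of $m_i\ge2$ blocks of size $b_i$. Let $K_i$ be the kernel of the primitive action of $H^0$ on these blocks.

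The group $H^0$ is generated by elements that move at most $4d-4$ cycles. Some such generator lies outside $K_i$, and it moves at least two blocks of $O_j$ for every $j$ with $K_j=K_i$. Hence
\begin{equation}\label{blocks}
\sum_{j:\,K_j=K_i}b_j\le2d-2.
\end{equation}
In particular $m_i\ge d^{(1-\epsilon)n}$ for large $n$. By Jordan's theorem, a primitive group that contains a nontrivial element moving at most $4d-4$ points contains the alternating group, once its degree is large in terms of $d$ \cite[Thm.~3.3D]{DM}. So $H^0/K_i$ is $A_{m_i}$ or $S_{m_i}$.

It follows that $K_i$ is the centralizer in $H^0$ of a chief factor isomorphic to $A_{m_i}$. Distinct kernels therefore give distinct terms of a chief series, and so distinct composition factors of $H^0$ and of $H$. By \eqref{blocks}, the orbits with kernel $K_i$ contain at most $(2d-2)m_i$ cycles. Choosing one index for each kernel proves the proposition.
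\end{proof}

\begin{proof}[Proof of Theorems \ref{general} and \ref{compact}]
The group $G_n$ itself has relative genus $\gen(K)$. For $G_{n,t}$, take $H_1\le H$ as in Lemma \ref{special}. The $H_1$-orbit of a point is smaller than its $H$-orbit by a factor of at most $2D$. Also, $H_1$ and $H$ have the same large alternating composition factors, and these are composition factors of $G_{n,t}$.

Theorem \ref{general}(a) thus follows from Theorem \ref{main}(a), and Theorem \ref{general}(b) from Proposition \ref{alternating}. Part (c) follows from (b), applied with a smaller $\epsilon$, and Stirling's formula. In the compact case, Theorem \ref{main}(b) shows that all but $o(N)$ points lie in orbits of size at least $c_0N/(2D)$. There are $O(D)$ such orbits, which proves Theorem \ref{compact}.
\end{proof}

\section{The families $P(z)+t$}\label{translates}

For these families $\Lambda=\mathbb A^1$, and no cover is needed: the finite critical points are constant, and they serve as entry points with $q=1$. They all escape when $|t|$ is large, so the bifurcation locus is compact. Each has canonical height $1/d$, so $h=(d-1)/d$.

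\begin{proof}[Proof of Theorem \ref{giant}]
Let $X$ be the set of roots of $f^n(z)-z$. At the place $\infty$, the disc $|z|\le|t|^{1/d}$ carries $d$ inverse branches of $f$. Their images are at mutual distance $|t|^{1/d}$, and each branch contracts by the factor $|t|^{-h}$. Hence $X$ is in bijection with the words of length $n$ in $d$ letters. If the words of $x\ne y$ agree in exactly their first $j$ letters, then $\log|x-y|_\infty=1/d-hj$. Moreover,
\[\sum_{x\ne y}\log|x-y|_\infty=\sum_x\log|\lambda(x)-1|_\infty=hnN,\]
where $\lambda(x)=(f^n)'(x)$.

Let $X=S\sqcup S'$ be any partition. For a word $w$ of length $j<n$, let $s_w$ be the number of elements of $S$ beginning with $w$. By the Cauchy--Schwarz inequality, the number of pairs in $S\times S'$ that agree in at least their first $j$ letters is
\[\sum_ws_w(d^{n-j}-s_w)\le|S||S'|d^{-j}.\]
Therefore
\begin{equation}\label{resultant}
\sum_{x\in S,\,y\in S'}\log|x-y|_\infty\ge|S||S'|\Big(\frac1d-h\sum_{j=1}^{n-1}d^{-j}\Big)=\frac{|S||S'|}N.
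\end{equation}

Now let $H\le G_n$ have relative genus at most $2$, and let $S\subseteq\Omega$ be stable under $H$. The elements of $X$ are integral at every finite place. By the product formula, the nonnegative terms $\E\ord_v(\sigma x-\sigma y)$, over all finite $v$ and all $x\ne y$ in $X$, add up to $hnN$. By Lemma \ref{internal} and \eqref{half}, pairs lying in a single $H^0$-orbit already contribute $hnN-o(N)$. So the pairs in $S\times S'$ contribute $o(N)$.

Apply the product formula again, and use \eqref{resultant} for each partition $\sigma S\sqcup\sigma S'$. We obtain $|S||S'|=o(N^2)$, uniformly in $S$ and $H$. Hence $H$ has an orbit of size $(1-o(1))N$. Taking $H=G_n$ proves the first assertion, and Lemma \ref{special} with $D=1$ gives the second.
\end{proof}

\section{Examples and a density statement}\label{examples}

Both of the following families are admissible and have compact bifurcation locus.

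For $f_t(z)=z(z+t)^2$ we have
\[f_t^n(z)-z=z(\Pi-1)(\Pi+1),\qquad\Pi=\prod_{j=0}^{n-1}(f_t^j(z)+t).\]
No factor has degree greater than $3^n/2$, so more than one orbit may be needed in Theorem \ref{compact}.

For $f_t(z)=z^3+tz$ and even $n$, the polynomial $f_t^{n/2}(z)+z$ divides $f_t^n(z)-z$. It accounts for about $3^{n/2}$ points of exact period $n$, so small factors do occur. In this family $G_n$ also commutes with $z\mapsto-z$, which forces $\log|G_n|\le(\frac12+o(1))\log|W_n|$.

Finally, Krumm \cite{Krumm} used his finiteness theorem to show that, for most primes $p$, the map $z^2+t$ has no $p$-adic point of period $n$. For the large orbits, a statement of this kind holds in every family covered by Theorem \ref{compact}.

\begin{cor}
Let $f$ be admissible with compact bifurcation locus. There is a constant $C$ with the following property. Given $\epsilon>0$, for large $n$ and all but finitely many $t\in\Lambda(k)$, there is a Galois-stable set $T$ of at least $(1-\epsilon)d^n$ points of exact period $n$ of $f_t$ such that the primes $\mathfrak p$ of $k$ for which $T$ has a $k_{\mathfrak p}$-rational point have density at most $C/n$.
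\end{cor}
\begin{proof}
By the proof of Theorem \ref{compact}, we may let $T$ be the union of the orbits of size at least $c\,d^n$, for a suitable constant $c>0$. This set is invariant under $f_t$ and consists of at most $C$ orbits. An element of $G_{n,t}$ thus fixes at most $C$ points of $T$ on average. An element that fixes one point fixes its whole cycle, so the proportion of elements with a fixed point in $T$ is at most $C/n$. The Chebotarev density theorem completes the proof.
\end{proof}

\end{document}
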